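\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Fractional problems with arbitrary growth]{Stable solutions of fractional elliptic problems\\ with arbitrary growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R11, 35B65, 35B35, 35J61}
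\keywords{Fractional equation, stable solution, extremal solution, H\"older estimate}

\begin{document}

\begin{abstract}
We study the regularity of stable solutions, and in particular of local minimizers, of
$$\Ds u=f(x,u),$$
where $s\in(0,1)$ and $f$ is nonnegative. No growth, monotonicity or convexity in $u$ is assumed.

We show that in every dimension a weighted $L^1$ norm of a stable solution controls its local $H^{s+\beta}$ norm for all $\beta<1/2$. When $n\le\max\{2,10s\}$ it also controls a H\"older norm. Hence extremal solutions in convex domains are bounded in these dimensions. In the opposite direction, we prove that the extremal solution of the fractional Gelfand problem in a ball is unbounded in the whole range where this was expected, which includes all $n\ge10$.

For $s\ge 9/10$, stable solutions therefore satisfy a universal H\"older estimate exactly when $n\le9$. This is the fractional version of the interior theorem of Cabr\'e, Figalli, Ros-Oton and Serra. For smaller $s$ some intermediate dimensions remain open.

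Sections 1 and 2 present the problem and the results, and Section 3 fixes the analytic setting. Sections 4, 5 and 6 contain the Sobolev estimate, the H\"older estimate and the singular extremal solution.
\end{abstract}

\maketitle

\section{Introduction}

We begin by recalling the operator and the class of solutions that we deal with.

\subsection{The fractional Laplacian}
Let $s\in(0,1)$ and $K(x):=c_{n,s}|x|^{-n-2s}$. We write
$$\Ds u(x):=PV\int_{\R^n}\big(u(x)-u(x')\big)K(x-x')\,dx',$$
with $c_{n,s}$ chosen so that the symbol is $|\xi|^{2s}$. Inside double integrals, a prime on a function means that it is evaluated at $x'$. The associated bilinear form is
$$\langle u,w\rangle_s:=\frac12\iint_{\R^{2n}}K(x-x')\,(u-u')(w-w')\,dx\,dx',\qquad [u]_s^2:=\langle u,u\rangle_s .$$
The distribution $\Ds u$ is defined for all $u$ in the space $L^1_s$ of functions with
$$\|u\|_*:=\int_{\R^n}\frac{|u(x)|}{(1+|x|)^{n+2s}}\,dx<+\infty .$$

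\subsection{Stable solutions}
Dipierro, Medina and Valdinoci considered in \cite{DMV} the concave--convex equation
\begin{equation}\label{DMV}
\Ds u=\eps\,h\,u^q+u^p\quad\text{in }\R^n,
\end{equation}
with $0<q<1$ and $p=\frac{n+2s}{n-2s}$. Their first solution is a local minimizer of the energy. They prove its boundedness by a Moser iteration, which works as long as the nonlinearity grows at most like the critical power.

Above this power, general solutions can be singular. A local minimizer, however, also has a nonnegative second variation. It is natural to ask whether this property alone can replace the restriction on the growth.

\begin{defn}
Let $\Omega\subset\R^n$ be open, $I\subset\R$ be an open interval and $f=f(x,t)\in C^1(\Omega\times I)$. A function $u\in L^1_s\cap C(\Omega)$ with $u(\Omega)\subset I$ is a \emph{stable solution} of
\begin{equation}\label{eq}
\Ds u=f(x,u)\quad\text{in }\Omega
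\end{equation}
if \eqref{eq} holds in the sense of distributions and
\begin{equation}\label{stab}
\int_\Omega \partial_tf(x,u)\,\xi^2\,dx\le[\xi]_s^2\qquad\text{for every }\xi\in C_0^\infty(\Omega).
\end{equation}
\end{defn}

Our aim is to find a priori estimates for such solutions that do not depend on the behavior of $f$ in $t$.

\section{The problem studied in this paper}

\subsection{Fractional problems with arbitrary growth}
The main source of stable solutions is the Dirichlet problem
\begin{equation}\label{Dir}
\Ds u=\lambda f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ in }\R^n\setminus\Omega,
\end{equation}
where $\Omega$ is smooth and bounded and
\begin{equation}\label{fext}
f\in C^1([0,+\infty))\text{ is nondecreasing},\qquad f(0)>0,\qquad \lim_{t\to+\infty}f(t)/t=+\infty .
\end{equation}
As shown by Ros-Oton and Serra \cite{RS}, there is $\lambda^*\in(0,+\infty)$ with the following properties.
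\begin{itemize}
\item For $0<\lambda<\lambda^*$, problem \eqref{Dir} has a minimal bounded solution $u_\lambda$, which is positive and stable.
\item For $\lambda>\lambda^*$ there is no bounded solution.
\item As $\lambda\nearrow\lambda^*$, the functions $u_\lambda$ increase to a weak solution $u^*\in L^1(\Omega)$, called the \emph{extremal solution}.
\end{itemize}

When $s=1$, the boundedness of $u^*$ is a well-known problem of Brezis \cite{B,BV}. For $f(t)=e^t$ in a ball, $u^*$ is bounded if and only if $n\le9$, see \cite{JL}. For general nonlinearities, after the results of Nedev \cite{N} and Cabr\'e \cite{C} in low dimensions, Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} proved that stable solutions with $f\ge0$ satisfy a universal H\"older estimate for $n\le9$.

In the nonlocal case, for $n>2s$, the relevant constants are
$$G_{n,s}:=2^{2s}\,\frac{\Gamma(\frac n2)\,\Gamma(1+s)}{\Gamma(\frac{n-2s}2)},\qquad H_{n,s}:=2^{2s}\,\frac{\Gamma^2(\frac{n+2s}4)}{\Gamma^2(\frac{n-2s}4)} .$$
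The function $\log(G_{n,s}|x|^{-2s})$ solves $\Ds u=e^u$, and $H_{n,s}$ is the best constant in the fractional Hardy inequality. Thus this singular solution satisfies \eqref{stab} exactly when
\begin{equation}\label{JLc}
G_{n,s}\le H_{n,s}.
\end{equation}
Stable solutions are expected to be bounded whenever \eqref{JLc} fails. This happens for $n\le7$, for $n=8$ and $s>0.282\ldots$, and for $n=9$ and $s>0.632\ldots$, see \cite{R,CSP}. The earlier results that we know of are the following.
\begin{itemize}
\item In \cite{RS}, $u^*$ is shown to be bounded if $f$ is convex and $n<4s$. It is also bounded if $n<10s$ and $ff''/(f')^2$ has a limit at infinity.
\item For $f(t)=e^t$, Ros-Oton \cite{R} proved that $u^*$ is bounded whenever \eqref{JLc} fails, in a class of symmetric domains that includes balls. See \cite{HY} for the corresponding Liouville theorem.
\item For general $f$ in a ball, Sanz-Perela \cite{SP} obtained boundedness for $2\le n<2(s+2+\sqrt{2(s+1)})$.
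\item The closest work to ours is that of Cabr\'e and Sanz-Perela \cite{CSP}. For $s=1/2$ and $f$ nonnegative and convex, they proved a universal $H^{1/2}$ estimate, and a universal H\"older estimate when $n\le4$. Their geometric form of the stability condition requires both $s=1/2$ and the convexity of $f$.
\end{itemize}

\subsection{Statement of the main results}
We assume that, for some $\Lambda\ge0$,
\begin{equation}\label{H}
f\ge0\qquad\text{and}\qquad|\nabla_xf|\le\Lambda f .
\end{equation}
Any nonnegative $f=f(t)$ is allowed, with $\Lambda=0$. Our first result holds in all dimensions.

\begin{theorem}\label{TH1}
Let $n\ge1$, $s\in(0,1)$ and $\beta\in(0,1/2)$. Let $u$ be a stable solution of \eqref{eq} in $B_1$, with $f$ satisfying \eqref{H}. Then
$$\|u\|_{H^{s+\beta}(B_{1/2})}+\|\nabla u\|_{L^1(B_{1/2})}\le C\|u\|_*,$$
where $C$ depends only on $n$, $s$, $\beta$ and $\Lambda$.
\end{theorem}

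The main result of the paper is the following.

\begin{theorem}\label{TH2}
Let $s\in(0,1)$ and
\begin{equation}\label{dim}
n\le\max\{2,\,10s\}.
\end{equation}
Let $u$ be a stable solution of \eqref{eq} in $B_1$, with $f$ satisfying \eqref{H}. Then
$$\|u\|_{C^\alpha(\overline{B_{1/2}})}\le C\|u\|_*,$$
where $\alpha\in(0,1)$ and $C$ depend only on $n$, $s$ and $\Lambda$.
\end{theorem}

For $s=1/2$, this removes the convexity assumption of \cite{CSP} and adds the dimension $n=5$. For $s\ne1/2$ and $n\ge2$, we are not aware of any earlier estimate that is independent of $f$ and needs no symmetry.

Theorem \ref{TH2} has the following consequences. Item (ii) is a nonlocal counterpart of a theorem of Dupaigne and Farina \cite{DF}.

\begin{corollary}\label{COR1}
Assume \eqref{dim}.
\begin{itemize}
\item[(i)] If $u$ is as in Theorem \ref{TH2} and $u\ge0$ in $\R^n$, then $\sup_{B_{1/2}}u\le C\inf_{B_{1/2}}u$, with $C=C(n,s,\Lambda)$.
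\item[(ii)] If $f=f(t)\ge0$, every stable solution in $\R^n$ that is bounded from below is constant.
\item[(iii)] Let $\eps>0$, $q\in(0,1)$, and let $p>1$ be arbitrary. Let $h\in C^1(\R^n)$ be positive, with $|\nabla h|\le\Lambda h$. Then every positive stable solution of \eqref{DMV} is bounded by a constant that depends only on $n$, $s$, $\Lambda$ and $p$.
\end{itemize}
\end{corollary}

\begin{corollary}\label{COR2}
Assume \eqref{dim} and \eqref{fext}, and let $\Omega$ be smooth, bounded and convex. Then the extremal solution of \eqref{Dir} is bounded.
\end{corollary}

We also show that extremal solutions can be singular. To our knowledge, no example was available for \eqref{Dir} with $s<1$.

\begin{theorem}\label{TH3}
Let $\Omega=B_1$ and $f(t)=e^t$. Suppose that $n>2s$ and that \eqref{JLc} holds, which is the case for all $s\in(0,1)$ if $n\ge10$. Then
\begin{equation}\label{below}
\lambda e^{u_\lambda(x)}\le G_{n,s}|x|^{-2s}\qquad\text{for all }x\in B_1\setminus\{0\}\text{ and }\lambda\in(0,\lambda^*),
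\end{equation}
and $u^*$ is unbounded.
\end{theorem}

Together with \cite{R}, this gives the exact threshold for the fractional Gelfand problem in a ball, for every $s$. It also shows that the estimate in Theorem \ref{TH2} is false for $n\ge10$. Hence, \emph{for $s\ge9/10$, Theorem \ref{TH2} and Corollary \ref{COR2} hold if and only if $n\le9$}. For $s<9/10$ we do not reach the expected range: the dimensions $n>\max\{2,10s\}$ in which \eqref{JLc} fails remain open.

The proof of Theorem \ref{TH2} follows the general plan of \cite{CFRS,CSP} and tests \eqref{stab} with $|\nabla u|$ and with $x\cdot\nabla u$. The first choice goes back to Sternberg and Zumbrun \cite{SZ}. Related nonlocal inequalities, and their use to bound the total variation, appear in \cite{CSV,CCS}.

The new ingredient is Lemma \ref{key}. We write $\Ds u$ as the convolution of $\nabla u$ with an odd kernel. After symmetrization, the product of $|\nabla u|$ with any mollification of $\Ds u$ involves only differences of unit normals to the level sets, up to lower order terms. These differences are exactly what stability controls. Since $\Ds u\ge0$, we gain almost half a derivative over the energy, for every $s$.

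The second test function is handled in the extension of \cite{CS}, as in \cite{CSP}. We add an angular weight that lets us include the case $n=10s$.

For Theorem \ref{TH3} we compare with the singular solution, as in \cite{JL,BV}. The exterior data are not ordered, so the maximum principle does not apply. We replace it by a planar argument on the nodal domains of the extension, a technique taken from \cite{FLS,FW}.

\section{Functional analytical setting}

In this section we fix the notation and collect some linear facts. Unless we say otherwise, $C$ and $c$ are positive constants that depend only on $n$, $s$ and $\Lambda$.

A stable solution in one variable, seen as a function of two variables, is still a stable solution, because $|\xi|^{2s}\ge|\xi_1|^{2s}$. The two norms $\|\cdot\|_*$ are comparable. So we may suppose that $n\ge2$, and we set
$$\sigma:=\frac{n-2s}2>0 .$$

\subsection{Scaling and localization}
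Let $\cU$ be the set of all stable solutions in $B_1$, as $f$ ranges over the nonlinearities satisfying \eqref{H}. If $u\in\cU$, $B_r(x_0)\subset B_1$, $a>0$ and $b\in\R$, then
\begin{equation}\label{scal}
a\big(u(x_0+r\,\cdot)-b\big)\in\cU\qquad\text{and}\qquad\|u(x_0+r\,\cdot)\|_*\le Cr^{-n}\|u\|_* .
\end{equation}
For $u\in\cU$ we put
$$g:=f(\cdot,u),\qquad V:=\partial_tf(\cdot,u),\qquad F:=(\nabla_xf)(\cdot,u).$$
By interior regularity (see \cite{Si,RS2}), $u\in C^{1,\gamma}_{\rm loc}(B_1)$ for some $\gamma\in(s,1)$. Thus $\nabla u\in H^s_{\rm loc}(B_1)$ and
$$\nabla g=V\nabla u+F,\qquad g\ge0,\qquad|F|\le\Lambda g .$$
By density, \eqref{stab} holds for all $\xi\in H^s(\R^n)$ with compact support in $B_1$.

We fix smooth cut-off functions with values in $[0,1]$:
\begin{gather*}
\zeta\in C_0^\infty(B_{3/4}),\ \ \zeta=1\text{ in }B_{5/8};\qquad \eta\in C_0^\infty(B_{3/8}),\ \ \eta=1\text{ in }B_{1/4};\\
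\eta_1\in C_0^\infty(B_{1/8}),\ \ \eta_1=1\text{ in }B_{1/16};\qquad \eta_2\in C_0^\infty(B_{1/16}),\ \ \eta_2=1\text{ in }B_{1/32}.
\end{gather*}
Testing the equation with $\zeta$, we get
\begin{equation}\label{mass}
\int_{B_{1/2}}g\,dx\le C\|u\|_* .
\end{equation}
The function $v:=\zeta u$ belongs to $C_0^{1,\gamma}(\R^n)$. With $E:=-\Ds((1-\zeta)u)$, it satisfies
\begin{equation}\label{loc}
\Ds v=g+E\ \text{ in }B_{1/2},\qquad\|E\|_{C^1(B_{1/2})}\le C\|u\|_* .
\end{equation}

Let $\varphi\in C_0^\infty(B_1)$ be radial and nonnegative, with integral $1$ and positive on $\overline{B_{1/2}}$. We set $\varphi_t:=t^{-n}\varphi(\cdot/t)$, and $\varphi_0$ is the Dirac mass. The kernel
$$k(x):=|x|^{2-n-2s}$$
is a positive multiple of the kernel of $(-\Delta)^{s-1}$. For all $t>0$,
\begin{equation}\label{ker}
\varphi_t*k\le Ck\qquad\text{and}\qquad|\nabla\varphi_t*k|(x)\le C|x|^{1-n-2s}.
\end{equation}
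Indeed, by scaling we may take $t=1$. Then both left hand sides are bounded and have the stated decay at infinity.

\subsection{An extended problem}
We write $X=(x,y)\in\R^{n+1}_+$. The extension of $w\in L^1_s$ is
$$W(x,y):=c\int_{\R^n}\frac{y^{2s}\,w(x')}{(|x-x'|^2+y^2)^{(n+2s)/2}}\,dx',$$
where the kernel has integral $1$. It solves ${\rm div}(y^{1-2s}\nabla W)=0$. By \cite{CS}, there is $\kappa_s>0$ such that the measure $dm:=\kappa_sy^{1-2s}dX$ has the following property. If $w\in H^s(\R^n)$ and $\Phi$ has finite energy and trace $\phi$, then
\begin{equation}\label{ext}
\int_{\R^{n+1}_+}\nabla W\cdot\nabla\Phi\,dm=\langle w,\phi\rangle_s\qquad\text{and}\qquad[\phi]_s^2\le\int_{\R^{n+1}_+}|\nabla\Phi|^2\,dm .
\end{equation}
The identity remains true for $w\in H^s_{\rm loc}(\R^n)\cap L^1_s$ if $\Phi$ has bounded support.

From now on $U$ is the extension of $v$. The function $(1+|x|^2)^{-\sigma}$ is a multiple of the extremal of the Sobolev inequality, and its fractional Laplacian is a multiple of $(1+|x|^2)^{-(n+2s)/2}$. Therefore
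\begin{equation}\label{repr}
U(x,y)=c\int_{\R^n}\frac{\Ds v(x')}{(|x-x'|^2+y^2)^{\sigma}}\,dx' .
\end{equation}
Since $\nabla v$ and $\Ds v$ are bounded, it follows that
\begin{equation}\label{qual}
\nabla_xU\text{ and }y^{1-2s}\partial_yU\text{ are bounded in }\R^{n+1}_+ .
\end{equation}

\subsection{A weighted oscillation}
For $w\in L^1_s$ and $r\in(0,1]$ we define
$$\cO(w;r):=\min_{b\in\R}\|w(r\,\cdot)-b\|_*=\min_{b\in\R}\int_{\R^n}\frac{r^{2s}\,|w(x)-b|}{(r+|x|)^{n+2s}}\,dx .$$
This is a seminorm in $w$. Taking $b=w(0)$ and splitting the integral at $|x|=1/4$, we see that
\begin{equation}\label{osc}
\cO(w;r)\le C_a\,r^a\big(\|w\|_*+\|w\|_{C^a(B_{1/4})}\big)\qquad\text{for }a\in(0,s].
\end{equation}

\section{A universal Sobolev estimate and proof of Theorem \ref{TH1}}

Throughout this section $u\in\cU$ and $P:=\nabla v$. For a Borel set $D$ with compact closure in $B_1$, let
$$\cN(D):=\left(\iint_{D\times D}k(x-x')\,|\nabla u(x)|\,|\nabla u(x')|\,dx\,dx'\right)^{1/2}.$$
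The kernel $k$ is positive and positive definite, so $\cN$ is monotone and subadditive. We first prove all the estimates in terms of
$$\cT:=\cN(B_{3/4})^2+\|u\|_*^2,$$
and then we show that $\cT\le C\|u\|_*^2$.

Notice that $k$ is bounded below on $B_2$ and bounded above outside $B_{1/8}$. Also, $P=\nabla u$ in $B_{5/8}$, and $|P|\le|\nabla u|+C|u|$ on the support of $\zeta$. Hence
\begin{equation}\label{T}
\|P\|_{L^1(\R^n)}^2+\int_{B_{1/2}}|P|\,(k*|P|)\,dx\le C\cT .
\end{equation}

\subsection{Some consequences of stability in view of Theorem \ref{TH1}}
We consider the nonnegative quantities
$$\cS:=\iint_{\R^{2n}}K(x-x')\big(|P||P'|-P\cdot P'\big)\eta\eta'\,dx\,dx',\qquad J_t:=\int_{\R^n}\eta^2|P|\,(\varphi_t*g)\,dx .$$
The first one is finite, because $2(|P||P'|-P\cdot P')\le|P-P'|^2$.

\begin{lemma}\label{key}
We have $\cS\le C\cT$, and $J_t\le C\cT$ for every $t\in[0,1/8]$.
\end{lemma}

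\begin{proof}
\emph{Step 1: a bound for $\cS$.} Differentiating \eqref{loc}, we find that $\Ds P=VP+F+\nabla E$ weakly in $B_{1/2}$. We test this equation with $\eta^2P$ and use \eqref{stab} with $\xi:=\eta|P|$. We obtain
$$\langle P,\eta^2P\rangle_s-\int_{\R^n}\eta^2(F+\nabla E)\cdot P\,dx=\int_{\R^n}V\eta^2|P|^2\,dx\le\big[\eta|P|\big]_s^2 .$$
Moreover,
$$(\eta|P|-\eta'|P'|)^2-(P-P')\cdot(\eta^2P-\eta'^2P')=(\eta-\eta')^2P\cdot P'-2\big(|P||P'|-P\cdot P'\big)\eta\eta' .$$
Consequently,
$$\cS\le\frac12\iint_{\R^{2n}}K\,(\eta-\eta')^2P\cdot P'\,dx\,dx'+\int_{\R^n}\eta^2(F+\nabla E)\cdot P\,dx .$$
The function $K(\eta-\eta')^2$ is at most $Ck$, and it vanishes unless $x$ or $x'$ lies in $B_{3/8}$. So \eqref{T}, \eqref{loc} and $|F|\le\Lambda g$ give
\begin{equation}\label{S1}
\cS\le C\cT+\Lambda J_0 .
\end{equation}

\emph{Step 2: a bound for $J_t$.} Let $t\in(0,1/8]$. Since $\Ds v=-c\,{\rm div}(k*P)$, we have
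$$\varphi_t*\Ds v(x)=\int_{\R^n}L_t(x-x')\cdot P(x')\,dx',\qquad L_t:=-c\,\nabla\varphi_t*k .$$
The kernel $L_t$ is bounded and odd. Exchanging $x$ and $x'$, we thus get
$$\int_{\R^n}\eta^2|P|\,\varphi_t*\Ds v\,dx=\frac12\iint_{\R^{2n}}L_t(x-x')\cdot\big(\eta^2|P|P'-\eta'^2|P'|P\big)\,dx\,dx' .$$
Now we observe that
\begin{gather*}
\eta^2|P|P'-\eta'^2|P'|P=\eta\eta'\big(|P|P'-|P'|P\big)+(\eta-\eta')\big(\eta|P|P'+\eta'|P'|P\big),\\
\big||P|P'-|P'|P\big|^2=2|P||P'|\big(|P||P'|-P\cdot P'\big).
\end{gather*}
By \eqref{ker}, we know that $|L_t|\le C\sqrt{Kk}$ and $|L_t||\eta-\eta'|\le Ck$, uniformly in $t$. By the Cauchy--Schwarz inequality and \eqref{T}, the first term of the splitting contributes at most $C\sqrt{\cS\cT}$. The second contributes at most $C\cT$.

In $B_{3/8}$ we have $\varphi_t*g=\varphi_t*\Ds v-\varphi_t*E$. We conclude that
\begin{equation}\label{S2}
J_t\le C\sqrt{\cS\cT}+C\cT .
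\end{equation}
As $g$ is continuous, \eqref{S2} also holds for $t=0$. Inserting it into \eqref{S1} gives $\cS\le C\cT$, and then \eqref{S2} gives $J_t\le C\cT$.
\end{proof}

The sign of $g$ turns this bound into a gain of regularity.

\begin{lemma}\label{gain}
For every $\beta\in(0,1/2)$ we have $\|\eta_1u\|_{H^{s+\beta}(\R^n)}^2\le C_\beta\,\cT$.
\end{lemma}

\begin{proof}
Let $r\in(0,1/32]$ and $d:=v-\varphi_r*v$. We claim that
\begin{equation}\label{d}
[\eta_1d]_s^2\le Cr\,\cT .
\end{equation}
Since $|\partial_t(\varphi_t*v)|\le\varphi_t*|P|$, we have
$$|d|\le M_r*|P|,\qquad\text{where }M_r:=\int_0^r\varphi_t\,dt .$$
The kernel $M_r$ is even, has mass $r$ and is supported in $B_r$. We start from the identity
$$[\eta_1d]_s^2=\langle d,\eta_1^2d\rangle_s+\frac12\iint_{\R^{2n}}K\,(\eta_1-\eta_1')^2\,d\,d'\,dx\,dx' .$$
By \eqref{ker} and \eqref{T}, the last term is at most
$$C\int_{B_{1/8}}|d|\,(k*|d|)\,dx\le C\int_{B_{1/4}}|P|\,\big(M_r*k*M_r*|P|\big)\,dx\le Cr^2\cT .$$
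For the other term we use \eqref{loc} and $g\ge0$. In $B_{1/8}$ they give $|\Ds d|\le g+\varphi_r*g+C\|u\|_*$. Also, $\varphi_t*\varphi_r\le C\varphi_{4r}$ for $t\le r$. Therefore
\begin{align*}
\langle d,\eta_1^2d\rangle_s&\le\int_{B_{1/4}}|P|\,\big(M_r*g+M_r*\varphi_r*g+Cr\|u\|_*\big)\,dx\\
&\le\int_0^rJ_t\,dt+CrJ_{4r}+Cr\cT .
\end{align*}
Lemma \ref{key} now proves \eqref{d}.

We write $\eta_1u=\eta_1d+\eta_1(\varphi_r*v)$. For every integer $\ell\ge1$, the $H^\ell$ norm of the last term is at most $C_\ell\,r^{-\ell-n}\|u\|_*$. Thus, for $N\ge1$,
$$\int_{|\xi|\ge N}|\xi|^{2s}\,|\widehat{\eta_1u}|^2\,d\xi\le C_\ell\big(r+N^{2s-2\ell}r^{-2\ell-2n}\big)\cT .$$
We fix $\theta\in(2\beta,1)$, take $r:=N^{-\theta}/32$, and choose $\ell$ so large that the right hand side is at most $C_\theta N^{-\theta}\cT$. Then we multiply by $N^{2\beta}$ and sum over dyadic values of $N$. The frequencies $|\xi|\le1$ are controlled by $\|u\|_*$, and the lemma follows.
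\end{proof}

Next we show that $\cN$ is a lower order quantity.

\begin{lemma}\label{absorb}
For every $\delta>0$ there is $C_\delta$ such that $\cN(B_{1/32})\le\delta\,\cN(B_{3/4})+C_\delta\|u\|_*$.
\end{lemma}

\begin{proof}
Let $Q:=\eta_2\nabla u$ and $A:=|Q||Q'|-Q\cdot Q'\ge0$. Since $\eta_2\le\eta$, Lemma \ref{key} gives $\iint KA\le C\cT$. We have
\begin{equation}\label{split}
\cN(B_{1/32})^2\le\iint_{\R^{2n}}k\,Q\cdot Q'\,dx\,dx'+\iint_{\R^{2n}}kA\,dx\,dx' .
\end{equation}

The first term equals $c\int|\xi|^{2s-2}|\widehat Q|^2\,d\xi$. We have $Q=\eta_2\nabla(\eta_1u)$, and $|\widehat Q|\le C\|u\|_*$ for $|\xi|\le1$. So this term is at most $C\|\eta_1u\|_{H^s}^2+C\|u\|_*^2$. By Lemma \ref{gain} and interpolation, it is at most $\delta\cT+C_\delta\|u\|_*^2$.

We split the second term at $|x-x'|=\tau$, with $\tau\in(0,1)$, and get
$$\iint_{\R^{2n}}kA\,dx\,dx'\le C\tau^2\cT+2\tau^{2-n-2s}\|Q\|_{L^1}^2 .$$
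For $t\in(0,1)$ we have $\varphi_t*\varphi_t\le Ct^{2s}K$, and $\varphi_t*|Q|$ is supported in $B_2$. Hence
\begin{align*}
\|Q\|_{L^1}^2&\le C\big\|\varphi_t*|Q|\big\|_{L^2}^2=C\|\varphi_t*Q\|_{L^2}^2+C\iint_{\R^{2n}}(\varphi_t*\varphi_t)(x-x')\,A\,dx\,dx'\\
&\le C_t\|u\|_*^2+Ct^{2s}\cT .
\end{align*}
In the last step we integrated by parts in $\varphi_t*Q$. Choosing first $\tau$ and then $t$ small, we see that the second term in \eqref{split} is also at most $\delta\cT+C_\delta\|u\|_*^2$. The lemma follows by renaming $\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{TH1}}
We prove a more complete statement, which contains Theorem \ref{TH1}.

\begin{prop}\label{all}
Let $u\in\cU$, $R\in(0,1)$ and $\beta\in(0,1/2)$. Then
$$\|u\|_{H^{s+\beta}(B_R)}^2+\|\nabla u\|_{L^1(B_R)}^2+\int_{B_R}g\,|\nabla u|\,dx+\cS\le C_{R,\beta}\|u\|_*^2 .$$
\end{prop}

\begin{proof}
We use the absorption argument of \cite{Sim}. Lemma \ref{absorb} and \eqref{scal} give, whenever $B_r(x_0)\subset B_{7/8}$,
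\begin{equation}\label{resc}
r^{\frac n2+s}\,\cN(B_{r/32}(x_0))\le\delta\,r^{\frac n2+s}\,\cN(B_r(x_0))+C_\delta\|u\|_* .
\end{equation}
Let $M$ be the supremum of $r^{\frac n2+s}\cN(B_r(x_0))$ over all balls with $B_{2r}(x_0)\subset B_{7/8}$. It is finite, because $\nabla u$ is bounded in $B_{7/8}$.

We cover such a ball by a dimensional number of balls $B_{r/128}(x_i)$, with $x_i\in B_r(x_0)$. Each $B_{r/4}(x_i)$ is admissible in the definition of $M$. By subadditivity and \eqref{resc}, we obtain
$$M\le C\delta M+C_\delta\|u\|_*,$$
where $C$ does not depend on $\delta$. Thus $M\le C\|u\|_*$, and by another covering $\cT\le C\|u\|_*^2$.

Now \eqref{T} and Lemmata \ref{key} and \ref{gain} give the desired bound for $\cS$, and the other three bounds in $B_{1/16}$. These extend to $B_R$ by \eqref{scal} and a partition of unity.
\end{proof}

\section{H\"older regularity and proof of Theorem \ref{TH2}}

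In this section we show that $\cO(u;r)$ decays like a power of $r$. We let $u\in\cU$ and set
$$\cO_j:=\cO(u;2^{-j}),\qquad\theta_j:=2^{2\sigma j}\int_{B_{2^{-j}}}g\,dx .$$
After subtracting a constant, we may suppose that $\|u\|_*=\cO_0$. We also define
$$z:=x\cdot\nabla v\in H^s(\R^n)\qquad\text{and}\qquad Z:=X\cdot\nabla U .$$
The extension commutes with dilations, so $Z$ is the extension of $z$.

\subsection{Some preliminary lemmata towards the proof of Theorem \ref{TH2}}
The next two results do not use stability. They show that, since $g\ge0$, the values of $Z$ on the vertical axis control the oscillation of $u$.

\begin{lemma}\label{lin1}
We have $\displaystyle\sum_{j\ge0}\cO_j^2\le C\cO_0^2+C\sum_{j\ge1}\theta_j^2$.
\end{lemma}

\begin{proof}
Let $w(x):=c\int_{B_{1/2}}|x-x'|^{-2\sigma}g(x')\,dx'$ be the Riesz potential of the restriction of $g$ to $B_{1/2}$. By \eqref{mass}, $\|w\|_*\le C\cO_0$. The function $u-w$ is $s$-harmonic in $B_{1/2}$, and so $\|u-w\|_{C^1(B_{1/4})}\le C\cO_0$. From \eqref{osc} we get
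$$\cO(u-w;2^{-j})\le C2^{-sj}\cO_0 .$$

By scaling, $\cO(|\cdot-x'|^{-2\sigma};r)\le Cr^{-2\sigma}$ for every $x'$. If $r\le|x'|$, we rescale by $|x'|$ and use \eqref{osc}, and we obtain the better bound $C|x'|^{-2\sigma}(r/|x'|)^s$. We integrate these estimates against $g\ge0$, over $B_{2^{-j}}$ and over the dyadic annuli around it. This gives
$$\cO(w;2^{-j})\le C\sum_{i=1}^j2^{-s(j-i)}\theta_i\qquad\text{for }j\ge1 .$$
The lemma follows from Young's inequality for discrete convolutions.
\end{proof}

\begin{lemma}\label{lin2}
For $j\ge2$ we have $\theta_j\le C|Z(0,2^{-j})|+C2^{-2sj}\cO_0$.
\end{lemma}

\begin{proof}
Let $y:=2^{-j}$ and $\Gamma_y(x):=y^2(|x|^2+y^2)^{-\sigma-1}$. By \eqref{repr} and \eqref{loc},
$$-c\,Z(0,y)=\int_{\R^n}\eta\,\Gamma_y\,g\,dx+\int_{\R^n}\eta\,\Gamma_y\,E\,dx+\int_{\R^n}v\,\Ds\big((1-\eta)\Gamma_y\big)\,dx .$$
The first integral is at least $c\,\theta_j$, since $g\ge0$. The second is bounded in absolute value by $Cy^{2s}\cO_0$, since $\int\Gamma_y=Cy^{2s}$. The third is bounded in absolute value by $Cy^2\cO_0$, since $\|(1-\eta)\Gamma_y\|_{C^2(\R^n)}\le Cy^2$.
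\end{proof}

\subsection{The case $n\le10s$}
This condition is the same as $\sigma\le4s$. It enters only in the following lemma.

\begin{lemma}\label{rad}
If $n\le10s$, then $\displaystyle\sum_{j\ge4}Z(0,2^{-j})^2\le C\sum_{j\ge0}2^{-j}\cO_j^2$.
\end{lemma}

\begin{proof}
Let $\rho:=|X|$, and let $\vartheta\in[0,\pi/2]$ be the angle between $X$ and the hyperplane $\{y=0\}$. We take $\chi\in C_0^\infty([0,1/4),[0,1])$ with $\chi=1$ on $[0,1/8]$. For small $\delta>0$ we define
$$\psi(\rho):=\rho^{-\sigma}\chi(\rho)\big(1-\chi(\rho/\delta)\big),\qquad\omega(\vartheta):=\cos\big(\sigma\min\{\vartheta,\pi/8\}\big),\qquad\Psi:=\psi(\rho)\,\omega(\vartheta).$$
Then $\Psi$ is Lipschitz, has compact support, and has trace $\psi(|x|)$. In this proof a dot denotes the derivative of a function of one variable.

\emph{Step 1: use of stability.} From \eqref{loc} and the scaling of $\Ds$ we have, weakly in $B_{1/2}$,
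$$\Ds z=Vz+2s\,\Ds v+x\cdot(F+\nabla E).$$
By \eqref{stab} and \eqref{ext},
$$\int_{\R^n}Vz^2\psi^2\,dx\le\int_{\R^{n+1}_+}|\nabla(Z\Psi)|^2\,dm=\langle z,z\psi^2\rangle_s+\int_{\R^{n+1}_+}Z^2|\nabla\Psi|^2\,dm .$$
The terms with $V$ cancel, and we are left with
\begin{equation}\label{R1}
-2s\int_{\R^n}\Ds v\;z\,\psi^2\,dx\le\int_{\R^{n+1}_+}Z^2|\nabla\Psi|^2\,dm+\cR,
\end{equation}
where
$$\cR:=\int_{B_{1/4}}|x|^{2-2\sigma}\big(\Lambda g+|\nabla E|\big)|\nabla u|\,dx .$$
Proposition \ref{all}, applied to $u(r\,\cdot)$ minus a constant, gives
$$\int_{B_{r/2}}g|\nabla u|\,dx\le Cr^{n-1-2s}\cO(u;r)^2\qquad\text{and}\qquad\int_{B_{r/2}}|\nabla u|\,dx\le Cr^{n-1}\cO(u;r).$$
Summing over dyadic annuli, we find
\begin{equation}\label{R2}
\cR\le C\sum_{j\ge1}2^{-j}\big(\cO_j^2+\cO_0\cO_j\big)\le C\sum_{j\ge0}2^{-j}\cO_j^2 .
\end{equation}

\emph{Step 2: a Pohozaev identity.} Let $\phi:=\psi^2$. We recall that
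$$\nabla U\cdot\nabla Z=|\nabla U|^2+\tfrac12X\cdot\nabla|\nabla U|^2\qquad\text{and}\qquad{\rm div}(y^{1-2s}X)=(2\sigma+2)\,y^{1-2s}.$$
We use \eqref{ext} with $\Phi:=Z\phi$ and integrate by parts. There is no boundary term, because $y^{2-2s}|\nabla U|^2\to0$ uniformly as $y\to0$, by \eqref{qual}. The result is
\begin{equation}\label{R3}
\int_{\R^n}\Ds v\;z\,\phi\,dx=\int_{\R^{n+1}_+}\left(\frac{\dot\phi}{\rho}\,Z^2-\frac12\big(2\sigma\phi+\rho\dot\phi\big)|\nabla U|^2\right)dm .
\end{equation}

\emph{Step 3: conclusion.} In the region $\delta/4<\rho<1/8$ we have
$$2\sigma\phi+\rho\dot\phi=0,\qquad\frac{\dot\phi}\rho=-2\sigma\rho^{-2\sigma-2},\qquad|\nabla\Psi|^2=(\sigma^2\omega^2+\dot\omega^2)\,\rho^{-2\sigma-2}.$$
Elsewhere, the integrands with respect to $dm$ in \eqref{R1} and \eqref{R3} are bounded by $C\rho^{-2\sigma}|\nabla U|^2$.

The region $\rho\ge1/8$ contributes at most $C[v]_s^2\le C\cO_0^2$, by \eqref{ext} and Proposition \ref{all}. By \eqref{qual}, the region $\rho\le\delta/4$ contributes $O(\delta^2+\delta^{4s})$, with a constant that may depend on $u$. Hence
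$$\int_{\{\delta/4<\rho<1/8\}}\big(4s\sigma-\sigma^2\omega^2-\dot\omega^2\big)\frac{Z^2}{\rho^{2\sigma+2}}\,dm\le C\cO_0^2+\cR+O(\delta^2+\delta^{4s}).$$
For $\vartheta<\pi/8$ the bracket equals $\sigma(4s-\sigma)\ge0$. For $\vartheta>\pi/8$ it equals $4s\sigma-\sigma^2\cos^2(\sigma\pi/8)$, which is positive since $0<\sigma\le4s<4$. Letting $\delta\to0$, we get
\begin{equation}\label{R4}
\int_{\{\rho<1/8,\ \vartheta>\pi/8\}}\frac{Z^2}{\rho^{2\sigma+2}}\,dm\le C\cO_0^2+C\cR .
\end{equation}

Finally, let $D_j\subset\R^{n+1}_+$ be the ball of center $(0,2^{-j})$ and radius $2^{-j-1}$. For $j\ge4$ these balls lie in the domain of integration in \eqref{R4} and have bounded overlap. In $D_j$ the weight $y^{1-2s}\rho^{-2\sigma-2}$ is comparable to $2^{j(n+1)}$. So the interior estimates for ${\rm div}(y^{1-2s}\nabla Z)=0$ give
$$Z(0,2^{-j})^2\le C\int_{D_j}\frac{Z^2}{\rho^{2\sigma+2}}\,dm .$$
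We sum over $j$ and use \eqref{R4} and \eqref{R2}.
\end{proof}

\begin{prop}\label{dec1}
If $n\le10s$, there is $\alpha>0$ such that $\cO(u;r)\le Cr^\alpha\|u\|_*$ for all $u\in\cU$ and $r\in(0,1]$.
\end{prop}

\begin{proof}
Let $\Sigma_i:=\sum_{j\ge i}\cO_j^2$. This is finite by \eqref{osc}, since $u$ is $C^1$ in $B_1$. By \eqref{mass}, $\theta_j\le C\cO_0$ for $j=1,2,3$. So Lemmata \ref{lin1}, \ref{lin2} and \ref{rad} give
$$\Sigma_0\le C_1\sum_{j\ge0}2^{-j}\cO_j^2 .$$
The terms with $C_12^{-j}\le1/2$ can be absorbed in the left hand side. For the finitely many others we use $\cO_j\le C2^{nj}\cO_0$, which follows from \eqref{scal}. We obtain $\Sigma_0\le C_2\cO_0^2$, with $C_2>1$.

Applying this to $u(2^{-i}\,\cdot)\in\cU$, we find that $\Sigma_i\le C_2(\Sigma_i-\Sigma_{i+1})$. Hence
$$\cO_i^2\le\Sigma_i\le C_2\big(1-C_2^{-1}\big)^i\cO_0^2 .$$
The intermediate radii are covered by \eqref{scal}.
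\end{proof}

\subsection{The case $n=2$}
Here $s$ may be arbitrarily small. The bound on $\cS$ forces $u$ to be either small or almost one-dimensional at each small scale. In one dimension, Theorem \ref{TH1} already gives H\"older continuity.

\begin{lemma}\label{flat}
Let $n=2$. There are $\tau,\delta\in(0,1/2)$, depending only on $s$ and $\Lambda$, with the following property. If $u\in\cU$ and
\begin{equation}\label{small}
\Big(\int_{B_{1/2}}|\nabla u|\,dx\Big)^2-\Big|\int_{B_{1/2}}\nabla u\,dx\Big|^2\le\delta\,\cO(u;1)^2,
\end{equation}
then $\cO(u;\tau)\le\frac12\cO(u;1)$.
\end{lemma}

\begin{proof}
Take $u_i\in\cU$ with $\|u_i\|_*=\cO(u_i;1)=1$, satisfying \eqref{small} with $\delta=\delta_i\to0$. We claim that, along a subsequence,
\begin{equation}\label{cl}
\limsup_{i\to+\infty}\cO(u_i;\tau)\le C\tau^{s/2}\qquad\text{for all }\tau\in(0,1),
\end{equation}
with $C=C(s,\Lambda)$. Once we fix $\tau$ with $C\tau^{s/2}<1/2$, the lemma follows by contradiction.

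We apply Theorem \ref{TH1} with $\beta:=(1-s)/2$. Up to a subsequence, $u_i\to u_\infty$ in $L^2(B_{1/2})$, and $\|u_\infty\|_{H^{(1+s)/2}(B_{1/2})}\le C$.

Let $\nu_i$ be a unit vector in the direction of $\int_{B_{1/2}}\nabla u_i$. We may suppose that $\nu_i\to\nu$. By \eqref{small},
$$\int_{B_{1/2}}\big(|\nabla u_i|-\nu_i\cdot\nabla u_i\big)\,dx\le\sqrt{\delta_i}.$$
For any vector $P$ we have $|P-(\nu_i\cdot P)\nu_i|^2\le2|P|(|P|-\nu_i\cdot P)$, and $\nabla u_i$ is bounded in $L^1(B_{1/2})$. Therefore the component of $\nabla u_i$ orthogonal to $\nu_i$ tends to zero in $L^1(B_{1/2})$.

It follows that, in $B_{1/2}$, $u_\infty$ is a function of $x\cdot\nu$ alone. Its profile is bounded in $H^{(1+s)/2}(-1/4,1/4)$, which embeds in $C^{s/2}$. So $\|u_\infty\|_{C^{s/2}(B_{1/4})}\le C$.

Let $\tilde u_i$ be equal to $u_\infty$ in $B_{1/4}$ and to $u_i$ elsewhere. Then $\|u_i-\tilde u_i\|_*\to0$, and \eqref{osc} applied to $\tilde u_i$ proves \eqref{cl}.
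\end{proof}

\begin{prop}\label{dec2}
The conclusion of Proposition \ref{dec1} also holds for $n=2$ and every $s\in(0,1)$.
\end{prop}

\begin{proof}
Let $r\le1/2$. The left hand side of \eqref{small}, computed for $u(r\,\cdot)$, equals
$$r^{-2}\iint_{B_{r/2}\times B_{r/2}}\big(|P||P'|-P\cdot P'\big)\,dx\,dx'\le Cr^{2s}\cS\le Cr^{2s}\|u\|_*^2,$$
by Proposition \ref{all}. So either Lemma \ref{flat} applies to $u(r\,\cdot)$, or $\cO(u;r)\le Cr^s\|u\|_*$. Recalling \eqref{scal}, in both cases
$$\cO(u;\tau r)\le\tfrac12\,\cO(u;r)+Cr^s\|u\|_* .$$
Iterating this inequality gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{TH2} and of its corollaries}

\begin{proof}[Proof of Theorem \ref{TH2}]
For $x_0\in\overline{B_{1/2}}$, we apply Proposition \ref{dec1} or \ref{dec2} to $u(x_0+\cdot/2)$. We get
$$\min_{b\in\R}\ r^{-n}\int_{B_r(x_0)}|u-b|\,dx\le Cr^\alpha\|u\|_*\qquad\text{for }0<r\le1/2 .$$
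The theorem follows from Campanato's characterization of H\"older spaces.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR1}]
Let $x\in B_{1/2}$ and $r<1/4$. Since $u\ge0$ in $\R^n$ and $\Ds u\ge0$ in $B_1$, the Poisson formula for the ball (see \cite{L}) gives
$$u(x)\ge c\,r^{2s}\int_{\{|x'-x|>r\}}\frac{u(x')}{|x'-x|^{n+2s}}\,dx' .$$
Integrating against $r^{n-1}dr$ over $(0,1/4)$, we obtain
\begin{equation}\label{wH}
\|u\|_*\le C\inf_{B_{1/2}}u .
\end{equation}
With Theorem \ref{TH2}, this proves (i).

For (ii), we apply (i) to $u(R\,\cdot)-\inf_{\R^n}u$, with $\Lambda=0$, and let $R\to+\infty$.

In the setting of (iii), condition \eqref{H} holds with $I=(0,+\infty)$. From \eqref{mass} and \eqref{wH} we get $(\inf_{B_{1/2}}u)^p\le C\inf_{B_{1/2}}u$. So (i) bounds $u$ in $B_{1/2}$, and the same argument applies around any point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR2}]
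We use the following boundary estimate, proved by moving planes in \cite{RS}. If $\Omega$ is bounded and convex, there are $\delta_0,C_0>0$, depending only on $\Omega$, such that every bounded positive solution of \eqref{Dir} with $f$ locally Lipschitz satisfies
$$u\le C_0\|u\|_{L^1(\Omega)}\qquad\text{in }\{x\in\Omega:\ {\rm dist}(x,\partial\Omega)<\delta_0\}.$$
In the rest of $\Omega$ we apply Theorem \ref{TH2} to $u_\lambda$, in balls of radius $\delta_0$. Altogether,
$$\|u_\lambda\|_{L^\infty(\Omega)}\le C\|u_\lambda\|_{L^1(\Omega)}\le C\|u^*\|_{L^1(\Omega)},$$
with $C$ independent of $\lambda$. We conclude by letting $\lambda\nearrow\lambda^*$.
\end{proof}

\section{Existence of a singular extremal solution and proof of Theorem \ref{TH3}}

In this section $\Omega=B_1$, $f(t)=e^t$ and $n>2s$. We recall the Hardy inequality
\begin{equation}\label{Hardy}
H_{n,s}\int_{\R^n}\frac{\xi^2}{|x|^{2s}}\,dx\le[\xi]_s^2\qquad\text{for }\xi\in H^s(\R^n),
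\end{equation}
which is strict unless $\xi=0$, see \cite{FLSe}. The function $u_\infty(x):=\log(G_{n,s}|x|^{-2s})$ belongs to $H^s_{\rm loc}(\R^n)\cap L^1_s$ and solves $\Ds u_\infty=e^{u_\infty}$ in $\R^n$, see \cite{R}.

The minimal solution $u_\lambda$ is radial. It is continuous in $\R^n$ and lies in $H^s(\R^n)$, see \cite{RS2}. By density, it satisfies \eqref{stab} for all $\xi\in H^s(\R^n)$ that vanish outside $B_1$.

\subsection{Comparison with the singular solution}

\begin{lemma}\label{comp}
If \eqref{JLc} holds, then so does \eqref{below}.
\end{lemma}

\begin{proof}
Let $w:=u_\lambda+\log\lambda-u_\infty$. We have to prove that $w\le0$ in $B_1$. We know that
$$\Ds w=e^{u_\infty+w}-e^{u_\infty}\quad\text{in }B_1 .$$
For $|x|\ge1$, the function $w$ equals $2s\log|x|$ plus a constant, so it is increasing in $|x|$ there.

The extension of $\log|x|$ is $\log|X|$ plus a bounded function that is homogeneous of degree zero. Hence the extension $W$ of $w$ is continuous in $\overline{\R^{n+1}_+}\setminus\{0\}$. It tends to $-\infty$ at the origin and to $+\infty$ at infinity. We view $W$ as a function of $(r,y)$, $r=|x|$, in the closed quarter plane, and we set $W(0,0):=-\infty$. We also put $\mathcal E:=[1,+\infty)\times\{0\}$.

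Suppose that $\cD$ is a bounded connected component of $\{W<0\}$ or of $\{W>0\}$ that does not meet $\mathcal E$. Let $\Phi$ be equal to $W$ in $\cD$ and to zero elsewhere. Then $\Phi$ has finite energy and bounded support, and its trace $\phi$ vanishes outside $B_1$. So \eqref{ext} gives
\begin{equation}\label{nod}
[\phi]_s^2\le\int_{\R^{n+1}_+}|\nabla\Phi|^2\,dm=\int_{\R^{n+1}_+}\nabla W\cdot\nabla\Phi\,dm=\int_{B_1}\big(e^{u_\infty+w}-e^{u_\infty}\big)\phi\,dx .
\end{equation}

\emph{Step 1: the negative component at the origin meets $\mathcal E$.} Let $\cD_-$ be the component of $\{W<0\}$ that contains the origin. It is bounded, since $W\to+\infty$ at infinity. Suppose that it does not meet $\mathcal E$. Then \eqref{nod} holds with $\phi\not\equiv0$. Since $(e^w-1)w<w^2$ for $w<0$, we get
$$[\phi]_s^2<\int_{B_1}e^{u_\infty}\phi^2\,dx=G_{n,s}\int_{B_1}\frac{\phi^2}{|x|^{2s}}\,dx .$$
This contradicts \eqref{JLc} and \eqref{Hardy}. Hence there is a path in $\cD_-$ from $(0,0)$ to a point $(r_1,0)$ with $r_1\ge1$.

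\emph{Step 2: $w$ is nowhere positive in $B_1$.} Suppose that $W(r_0,0)>0$ for some $r_0\in(0,1)$. Let $\cD_+$ be the component of $\{W>0\}$ that contains $(r_0,0)$. We claim that $\cD_+$ does not meet $\mathcal E$.

Indeed, if $(r_2,0)\in\cD_+\cap\mathcal E$, then $r_2>r_1$, by the monotonicity of $w$ outside $B_1$. We would have two disjoint paths in the closed upper half-plane, one from $(0,0)$ to $(r_1,0)$ and one from $(r_0,0)$ to $(r_2,0)$. This is impossible, because $0<r_0<r_1<r_2$.

Since $W>0$ outside a large ball, an unbounded component of $\{W>0\}$ must meet $\mathcal E$. So $\cD_+$ is also bounded, and \eqref{nod} holds for it, with $\phi\not\equiv0$. Since $(e^w-1)w<e^ww^2$ for $w>0$, we get
$$[\phi]_s^2<\int_{B_1}e^{u_\infty+w}\phi^2\,dx=\int_{B_1}\lambda e^{u_\lambda}\phi^2\,dx .$$
This contradicts the stability of $u_\lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{TH3}}
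Estimate \eqref{below} is Lemma \ref{comp}. Letting $\lambda\nearrow\lambda^*$ and using \eqref{JLc}, we get
\begin{equation}\label{star}
\lambda^*e^{u^*}\le H_{n,s}|x|^{-2s}\quad\text{in }B_1 .
\end{equation}
Suppose, by contradiction, that $u^*$ is bounded. Let $\mathcal G$ be the Green operator of $\Ds$ in $B_1$. It maps $L^\infty(B_1)$ boundedly into $C^s(\overline{B_1})$, see \cite{RS2}, and so it is compact on $C(\overline{B_1})$. By monotone convergence, $u^*=\lambda^*\mathcal G(e^{u^*})$.

If $\xi\in C(\overline{B_1})$ satisfies $\xi=\lambda^*\mathcal G(e^{u^*}\xi)$, then $[\xi]_s^2=\int_{B_1}\lambda^*e^{u^*}\xi^2\,dx$. By \eqref{star} and the strict form of \eqref{Hardy}, this forces $\xi=0$. So the map $u\mapsto u-\lambda^*\mathcal G(e^u)$ has an invertible derivative at $u^*$, by the Fredholm alternative. The Implicit Function Theorem then gives bounded solutions of \eqref{Dir} for some $\lambda>\lambda^*$, which is impossible. Thus $u^*$ is unbounded.

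It remains to check that \eqref{JLc} holds when $n\ge10$. For $s\in[0,1]$, let $\ell(s):=\log(H_{n,s}/G_{n,s})$. Then
$$\ell(0)=0\qquad\text{and}\qquad\ell(1)=\log\frac{n-2}8\ge0 .$$
The function $T:=(\log\Gamma)''$ is decreasing on $(0,+\infty)$, and $\frac n2-s>1+s$. Therefore
$$\ell''(s)=\tfrac12T\big(\tfrac{n+2s}4\big)-\tfrac12T\big(\tfrac{n-2s}4\big)+T\big(\tfrac n2-s\big)-T(1+s)<0 .$$
So $\ell$ is concave, and hence nonnegative on $[0,1]$. This completes the proof of Theorem \ref{TH3}.\qed

\end{document}
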